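\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\def\iddbar{\sqrt{-1}\partial\bar\partial}
\def\C{\mathbb{C}}
\def\PP{\mathbb{P}}
\def\e{\varepsilon}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\BK}{BK}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\tr}{tr}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{conjecture}{Conjecture}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}
\title[Fang's conjecture]{On Fang's conjecture and the K\"ahler-Ricci flow of collapsed metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{K\"ahler-Ricci flow, bisectional curvature, collapsing, splitting theorem}
\subjclass[2020]{Primary 53E30; Secondary 53C55, 53C23}

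\begin{abstract}
A theorem of Bamler, Cabezas-Rivas and Wilking says that the K\"ahler-Ricci flow smooths a noncollapsed metric with bisectional curvature bounded below, and keeps the lower bound for a uniform time. We show that on compact manifolds the volume hypothesis can be replaced by an upper bound on averages of the scalar curvature. For bounded diameter this condition is necessary, and it is automatic unless the manifold is uniruled. Under it we prove that almost nonnegative bisectional curvature forces the universal cover to be biholomorphic to $\C^{n-r}\times N^r$, with $N$ Hermitian symmetric of compact type. This confirms a conjecture of Fang when the average scalar curvature is bounded, and in full for surfaces. We also obtain Betti number bounds and a finiteness theorem with no volume hypothesis.
\end{abstract}
\maketitle

\section{Introduction}
In \cite{BCW}, Bamler, Cabezas-Rivas and Wilking proved a smoothing theorem, whose compact K\"ahler case we recall. We write $\BK\geq-\e$ if
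\[
R(v,\bar v,w,\bar w)\geq-\e\left(|v|^2|w|^2+|\langle v,w\rangle|^2\right)
\]
for all $(1,0)$-vectors $v,w$. Manifolds are connected, and $V(x,r)$ is the volume of the ball $B(x,r)$.

\begin{thm}[Bamler--Cabezas-Rivas--Wilking]\label{thm-bcw}
Given $n$ and $v>0$, there are $\tau,C>0$ with the following property. Let $(M^n,g)$ be a compact K\"ahler manifold with $\BK\geq-\e$ for some $\e\in[0,1]$, and with $V(x,1)\geq v$ for all $x$. Then the K\"ahler-Ricci flow
\begin{equation}\label{eqn-KR}
\frac{\partial}{\partial t}g_{i\bar j}=-R_{i\bar j},\qquad g(0)=g,
\end{equation}
exists on $[0,\tau]$ and satisfies
\begin{equation}\label{eqn-smoothing}
\BK(g(t))\geq-C\e,\qquad |\Rm(g(t))|\leq C/t.
\end{equation}
\end{thm}

Let $S=g^{i\bar j}R_{i\bar j}$ be the scalar curvature. Our first result is that the same conclusion holds for arbitrarily collapsed metrics, provided that $S$ is bounded on average.

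\begin{thm}\label{thm-flow}
Given $n$ and $\Lambda$, there are $\tau,C>0$ with the following property. Let $(M^n,g)$ be a compact K\"ahler manifold with $\BK\geq-\e$ for some $\e\in[0,1]$, and with
\begin{equation}\label{eqn-average}
\frac1{V(x,1)}\int_{B(x,1)}S\,dV\leq\Lambda\qquad\text{for all }x\in M.
\end{equation}
Then the flow \eqref{eqn-KR} exists on $[0,\tau]$ and satisfies \eqref{eqn-smoothing}.
\end{thm}

Suppose that $\diam M\leq D$. Since $S\geq-n(n+1)$, volume comparison shows that \eqref{eqn-average} follows, with another constant, from an upper bound on the cohomological quantity
\[
\bar S=\frac1{\Vol M}\int_MS\,dV=2\pi n\,\frac{c_1(M)\cdot[\omega]^{n-1}}{[\omega]^n}.
\]
Such a bound is necessary: if the flow exists on $[0,\tau]$, then $[\omega]-2\pi\tau c_1(M)$ is a K\"ahler class, and so $\bar S<n/\tau$. In particular the hypotheses of Theorem \ref{thm-bcw} imply a bound on $\bar S$. If $M$ is not uniruled, then $K_M$ is pseudoeffective, by \cite{BDPP} in the projective case and by \cite{Ou} in general. In that case $\bar S\leq0$ for every K\"ahler metric.

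For nonnegative curvature, averages of $S$ were used to control the flow by Shi \cite{Shi2}, Ni-Tam \cite{NT} and Chan-Lee \cite{CL}, and to bound volume from below by Liu \cite{Liu2}. A flow from complete metrics of positive bisectional curvature, with no volume hypothesis, is constructed in \cite{OAI}. Our setting differs from these in allowing curvature of both signs.

The following conjecture is due to Fang \cite{Fang}; see also \cite{Huang}.

\begin{conjecture}[Fang]
There is $\e(n)>0$ such that every simply connected compact K\"ahler manifold $M^n$ with $\diam M\leq1$ and $\BK\geq-\e(n)$ is diffeomorphic to a Hermitian symmetric space of compact type.
\end{conjecture}

It asks for stability of the theorems of Howard-Smyth-Wu \cite{HSW} and Mok \cite{Mok}. By these, the universal cover of a compact K\"ahler manifold with $\BK\geq0$ is biholomorphic to $\C^{n-r}\times N^r$, with $N$ Hermitian symmetric of compact type. For complete manifolds with bounded nonnegative bisectional curvature, the corresponding splitting of the flat factor, conjectured by Wu-Zheng \cite{WZ}, was obtained by Yu \cite{Yu} from Cao's theorem \cite{Cao} on the K\"ahler-Ricci flow.

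Huang \cite{Huang} proved Fang's conjecture assuming an upper bound on the sectional curvature. Theorem \ref{thm-bcw} gives it assuming a lower bound on the volume. Either assumption bounds $\bar S$ from above. Using Theorem \ref{thm-flow}, we show that a bound on $\bar S$ alone is enough, and that the whole splitting is stable, for any fundamental group.

\begin{thm}\label{thm-splitting}
Given $n$ and $\Lambda$, there is $\e>0$ with the following property. Let $M^n$ be a compact K\"ahler manifold with $\diam M\leq1$, $\BK\geq-\e$ and $\bar S\leq\Lambda$. Then a finite unramified cover of $M$ is a holomorphic fibre bundle over a complex torus, whose fibre $N^r$ is a Hermitian symmetric space of compact type, with $0\leq r\leq n$. The universal cover of $M$ is biholomorphic to $\C^{n-r}\times N^r$.

The hypothesis on $\bar S$ can be omitted if $n\leq2$. It can also be omitted if $M$ is not uniruled, and then $M$ is finitely covered by a complex torus.
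\end{thm}

The last assertion is an almost flat manifold theorem that uses only a lower curvature bound. We do not settle Fang's conjecture for uniruled manifolds of dimension $n\geq3$ with unbounded $\bar S$.

In \cite{Gromov}, Gromov controlled the topology of possibly collapsed manifolds by a lower bound on the sectional curvature.

\begin{thm}[Gromov]\label{thm-gromov}
Let $M$ be a closed Riemannian $m$-manifold with sectional curvature at least $-1$ and diameter at most $D$. Then the sum of its Betti numbers, over any field, is at most $C(m,D)$.
\end{thm}

This is false for Ricci curvature \cite{SY}. It also cannot be improved to finiteness of diffeomorphism types, even for simply connected manifolds of positive curvature \cite{AW}. For bisectional curvature, Theorem \ref{thm-flow} gives both the bound and finiteness.

\begin{cor}\label{cor-finite}
Consider the compact K\"ahler manifolds $M^n$ with $\BK\geq-1$, $\diam M\leq D$ and $\bar S\leq\Lambda$. If $\Lambda\geq0$, these include all non-uniruled ones that satisfy the first two conditions.
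\begin{enumerate}
\item Their Betti numbers over any field and their Chern numbers are bounded in terms of $n,D,\Lambda$.
\item Those which are simply connected or have a nonzero Chern number have volume at least $v(n,D,\Lambda)>0$. They belong to finitely many deformation classes of complex manifolds, and hence to finitely many diffeomorphism types.
\end{enumerate}
\end{cor}

\section{Proof of Theorem \ref{thm-flow}}
In this section we combine the three circle theorem of Liu \cite{Liu1} with a differential inequality from \cite{BCW}. The three circle theorem is used twice. On the initial metric it controls the loss of volume along the flow, and at positive times it controls the curvature.

Positive constants $C,c$ depend only on $n$ and $\Lambda$, and may change from line to line. Objects without a time subscript refer to the initial metric. We identify Hermitian tensors with real $(1,1)$-forms and put $\Delta=g^{i\bar j}\partial_i\partial_{\bar j}$. If $\BK\geq-\ell$ with $\ell\geq0$, then tracing and polarization give
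\begin{equation}\label{eqn-pointwise}
\Ric\geq-(n+1)\ell\,\omega,\qquad |\Rm|\leq C(|S|+\ell).
\end{equation}

Let $P_t=e^{t\Delta}$, with kernel $H_t$. By Li-Yau \cite{LY}, for $0<t\leq2$,
\begin{equation}\label{eqn-LY1}
H_t(x,y)\leq\frac{C}{V(x,\sqrt t)}e^{-c\,d(x,y)^2/t}.
\end{equation}
If moreover $d(x,y)\leq\sqrt t$, then
\begin{equation}\label{eqn-LY2}
H_t(x,y)\geq\frac c{V(x,\sqrt t)},\qquad H_t(x,\cdot)\leq CH_{2t}(y,\cdot).
\end{equation}
When $\BK\geq-1$, the distance $\rho=d(x,\cdot)$ satisfies
\begin{equation}\label{eqn-Hess}
\iddbar\rho\leq C\Big(1+\frac1\rho\Big)\omega,\qquad \nabla^2\rho(J\nabla\rho,J\nabla\rho)\leq\frac1\rho+2,
\end{equation}
by the second variation formula (see \cite{LW}). At cut points, all inequalities for distance functions are understood in the sense of Calabi's smooth upper supports.

For a function $u$, put $m_u(x,r)=\max_{\overline{B}(x,r)}u$. The first lemma is Liu's theorem with an inhomogeneous term.

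\begin{lem}\label{lem-circle}
Let $u$ be a smooth function on a compact K\"ahler manifold with $\BK\geq-1$. Suppose that $\iddbar u\geq-K\omega$, where $K>0$. Then for $0<r\leq s\leq\frac12$,
\[
m_u(x,2r)-m_u(x,r)\leq e^2\,\frac{m_u(x,1)-m_u(x,s)+K}{\log(1/s)}.
\]
\end{lem}

\begin{proof}
Write $m(r)=m_u(x,r)$ and $h(r)=\int_1^re^{-2\sigma}\sigma^{-1}d\sigma$. We claim that $m(r)+Kr^2$ is a convex function of $h(r)$. If not, there is $\lambda$ such that, for $p=\lambda h-Kr^2$, the function $m-p$ has a local maximum at some $r_0>0$. Note that
\begin{equation}\label{eqn-p}
p''+\Big(\frac1r+2\Big)p'\leq-4K.
\end{equation}

Since $m$ is nondecreasing, $p(r)\geq p(r_0)$ for $r$ slightly larger than $r_0$. With \eqref{eqn-p}, this forces $p'(r_0)>0$. Hence $m(r)<m(r_0)$ for $r<r_0$, and so $m(r_0)=u(y)$ for a point $y$ with $\rho(y)=r_0$. The function $u-p(\rho)$ has a local maximum at $y$. For $e=(\nabla\rho-\sqrt{-1}J\nabla\rho)/\sqrt2$, inequalities \eqref{eqn-Hess} and \eqref{eqn-p} give
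\[
-K\leq u_{e\bar e}(y)\leq\tfrac12\Big(p''+\Big(\frac1{r_0}+2\Big)p'\Big)\leq-2K.
\]
This contradiction proves the claim.

The slope of $m+Kr^2$ with respect to $h$ over $[r,2r]$ is therefore at most its slope over $[s,1]$. It remains to note that $h(2r)-h(r)\leq1$ and $h(1)-h(s)\geq e^{-2}\log(1/s)$.
\end{proof}

Next we smooth the Ricci form by the Hodge heat equation, as in \cite{Ni}.

\begin{lem}\label{lem-potential}
We can write $\Ric=\eta+\iddbar f$, with $f$ smooth and $|\eta|\leq C$, so that $m=m_f$ satisfies
\begin{align}
m(x,2r)&\leq m(x,r)+C&&(r>0),\label{eqn-doubling}\\
P_t\big(|f-m(x,\sqrt t)|\big)(x)&\leq C&&(0<t\leq1).\label{eqn-BMO}
\end{align}
\end{lem}

\begin{proof}
Since $S\geq-n(n+1)$, the averages of $|S|$ over unit balls are bounded. Volume comparison and \eqref{eqn-LY1} then give $P_1|S|\leq C$. Put
\[
\eta_s=\Ric+\iddbar\int_0^sP_\sigma S\,d\sigma,\qquad \eta=\eta_1,\qquad f=-\int_0^1P_\sigma S\,d\sigma.
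\]
Then $\tr\eta_s=P_sS$ and $\partial_s\eta_s=\iddbar\tr\eta_s$. As $\eta_s$ is closed, this is the Hodge heat equation
\[
(\partial_s-\Delta)\eta_{i\bar j}=R_{i\bar jk\bar l}\eta_{l\bar k}-\tfrac12(R_{i\bar k}\eta_{k\bar j}+\eta_{i\bar k}R_{k\bar j}).
\]
Let $\lambda_1\leq\dots\leq\lambda_n$ be the eigenvalues of $\eta_s$, and let $\mu=\lambda_1-\frac1n\tr\eta_s$. In the barrier sense,
\[
(\partial_s-\Delta)\mu\geq\sum_jR_{1\bar1j\bar j}(\lambda_j-\lambda_1)\geq-\sum_j(\lambda_j-\lambda_1)=n\mu.
\]
Hence $\mu(\cdot,1)\geq-e^nP_1(n+1+|S|)\geq-C$. Together with $|\tr\eta|\leq C$, this gives $|\eta|\leq C$. In particular $\iddbar f\geq-C\omega$.

We have $f\leq n(n+1)$ and $P_1f\geq-C$. So \eqref{eqn-LY2} gives $m(x,\frac12)\geq-C$. This proves \eqref{eqn-doubling} for $r\geq\frac12$, and Lemma \ref{lem-circle} with $s=\frac12$ proves it for $r\leq\frac12$. By iteration,
\begin{equation}\label{eqn-growth}
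f\leq m(x,r)+C_1\sqrt{1+d(x,\cdot)^2/r^2}\qquad(r>0).
\end{equation}

Put $u=f-m(x,\sqrt t)$, and choose $y\in\overline B(x,\sqrt t)$ with $u(y)=0$. Since $\Delta u\geq-C$, we have $P_{2t}u(y)\geq-C$. By \eqref{eqn-growth} and \eqref{eqn-LY1}, we have $P_{2t}u^+(y)\leq C$. Thus $P_{2t}|u|(y)\leq C$, and \eqref{eqn-BMO} follows from \eqref{eqn-LY2}.
\end{proof}

Choose $\tau_0=\tau_0(n,\Lambda)\leq1$ so that $\frac12\omega\leq\omega-t\eta\leq2\omega$ for $0\leq t\leq\tau_0$. The flow exists as long as $[\omega]-t[\Ric]$ is a K\"ahler class \cite{TZ}, so it exists on $[0,\tau_0]$. Put
\[
f_t=f+\log\frac{\omega^n}{\omega_t^n},\qquad \varphi_t=\int_0^tf_s\,ds.
\]
Since the minimum of the scalar curvature is nondecreasing,
\begin{equation}\label{eqn-identities}
\Ric_t=\eta+\iddbar f_t,\quad \omega_t=\omega-t\eta-\iddbar\varphi_t,\quad \partial_tf_t=S_t\geq-C.
\end{equation}
The next estimate uses no other information on the curvature at positive times.

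\begin{lem}\label{lem-volume}
There is $\tau_1=\tau_1(n,\Lambda)>0$ such that, for $0<t\leq\tau_1$ and $x\in M$,
\begin{align}
|f_t(x)-f_s(x)|&\leq C\qquad(t/2\leq s\leq t),\label{eqn-dyadic}\\
\Vol_{g(t)}B(x,\sqrt t)&\geq c\,V(x,\sqrt t).\label{eqn-volume}
\end{align}
\end{lem}

\begin{proof}
We first show that
\begin{equation}\label{eqn-phi}
|\varphi_t(x)/t-m(x,\sqrt t)|\leq C
\end{equation}
for small $t$. Let $b$ be the right side of \eqref{eqn-growth} with $r=B\sqrt t\leq1$. By \eqref{eqn-Hess}, $\iddbar b\leq Cr^{-2}\omega$. Fix $B=B(n,\Lambda)\geq1$ so large that $\iddbar b\leq\omega/(4t)$.

Suppose that $\varphi_s-s(b+n\log4+1)$ has a positive maximum on $M\times[0,t]$. At that point $s>0$ and $\iddbar\varphi_s\leq\omega/4$. So $\omega_s\geq\omega/4$, and
\[
\partial_s\varphi_s=f_s\leq f+n\log4\leq b+n\log4.
\]
The time derivative is then negative at the maximum, which is impossible. Hence $\varphi_t(x)/t\leq m(x,B\sqrt t)+C$. By \eqref{eqn-doubling}, this is the upper bound in \eqref{eqn-phi}.

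For the lower bound, \eqref{eqn-identities} gives $\Delta\varphi_t\leq2n$ and $\varphi_t\geq tf-Ct$. So, by \eqref{eqn-BMO},
\[
\varphi_t(x)\geq P_t\varphi_t(x)-2nt\geq tP_tf(x)-Ct\geq t\,m(x,\sqrt t)-Ct.
\]

Since $f_s+Cs$ is nondecreasing in $s$,
\[
\varphi_t/t-Ct\leq f_t\leq(\varphi_{2t}-\varphi_t)/t+Ct.
\]
With \eqref{eqn-phi} and \eqref{eqn-doubling}, this gives $|f_t-m(\cdot,\sqrt t)|\leq C$, and \eqref{eqn-dyadic} follows. It also gives $f_t\leq m(x,\sqrt t)+C$ on $B(x,\sqrt t)$. By \eqref{eqn-BMO} and \eqref{eqn-LY2}, the average of $f_t-f$ over this ball is at most $C$. As $dV_t=e^{f-f_t}dV$, Jensen's inequality gives \eqref{eqn-volume}.
\end{proof}

After decreasing $\tau_1$, volume comparison also gives
\begin{equation}\label{eqn-tail}
\int_Me^{-d(x,\cdot)/\sqrt t}\,dV\leq CV(x,\sqrt t)\qquad(0<t\leq\tau_1).
\end{equation}
Let $\ell(x,t)$ be the least nonnegative number such that $\BK(g(t))\geq-\ell(x,t)$ at $x$. In the next two lemmas we assume that
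\begin{equation}\label{eqn-apriori}
0<t_1\leq\tau_1\qquad\text{and}\qquad\ell\leq1/t_1\ \text{ on }M\times[0,t_1].
\end{equation}
The constants do not depend on $t_1$.

\begin{lem}\label{lem-upper}
Under \eqref{eqn-apriori}, $|\Rm|\leq C/t$ on $M\times(0,t_1]$.
\end{lem}

\begin{proof}
Let $A$ be the maximum of $t|\Rm|$ on $M\times[0,t_1]$, attained at $(x,t)$. We may assume that $A$ is large. Since $\Ric_s\geq-(n+1)\omega_s/t$ for $s\leq t$, we have $\omega_t\leq C\omega_{t/2}$. By \eqref{eqn-dyadic}, $\omega_{t/2}^n\leq C\omega_t^n$. Hence $\omega_{t/2}\leq C\omega_t$. Put
\[
u=\frac2t\int_{t/2}^t(f_t-f_s)\,ds.
\]
Then $|u|\leq C$ by \eqref{eqn-dyadic}, and
\[
\iddbar u=\Ric_t-\frac2t(\omega_{t/2}-\omega_t)\geq\Ric_t-\frac Ct\omega_t.
\]

For the rest of this proof, all quantities refer to the metric $g(t)/t$. It has $\BK\geq-1$, and
\[
\iddbar u\geq-C\omega,\qquad\Delta u\geq S-C.
\]
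Also $|\Rm|(x)=A$. By the choice of $(x,t)$ and Shi's estimate \cite{Shi1}, $|\nabla\Rm|\leq CA^{3/2}$. By \eqref{eqn-pointwise}, there is therefore $c_1>0$ such that
\[
\Delta u\geq c_1A\quad\text{on }B(x,2r),\qquad r=c_1A^{-1/2}\leq\tfrac12.
\]

Choose $y\in\overline B(x,r)$ with $u(y)=m_u(x,r)$. By Laplacian comparison, for a small $c_2>0$ the function $u-c_2A\,d(y,\cdot)^2$ has no local maximum in $B(y,r)$. Its maximum over the closed ball is thus attained at distance $r$ from $y$. Using Lemma \ref{lem-circle} with $s=r$, we get
\[
c_2c_1^2\leq m_u(x,2r)-m_u(x,r)\leq\frac C{\log(1/r)}.
\]
So $r\geq c$, which means that $A\leq C$.
\end{proof}

\begin{lem}\label{lem-lower}
There is $L=L(n,\Lambda)\geq1$ such that, under \eqref{eqn-apriori}, $\ell\leq L\e$ on $M\times[0,t_1]$.
\end{lem}

\begin{proof}
By \cite[Section 2]{BCW}, along any K\"ahler-Ricci flow,
\[
(\partial_t-\Delta_t)\ell\leq S_t\ell+C(n)\ell^2
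\]
in the barrier sense. Let $\Phi>0$ solve $(\partial_t-\Delta_t)\Phi=S_t\Phi$ with $\Phi(\cdot,0)=1$. By \eqref{eqn-apriori} and the maximum principle, $\ell\leq C\e\Phi$. It suffices to bound the maximum $Q$ of $\Phi$ on $M\times[0,t_1]$. We may assume that it is attained at $(x,t)$ with $t>0$. We estimate
\[
I=\int_Me^{-d_t(x,\cdot)/\sqrt t}\,\Phi(\cdot,t)\,dV_t
\]
from both sides.

On $[t/2,t]$, Lemma \ref{lem-upper} and Shi's estimate give $|S_s|\leq C/t$ and $|\nabla S_s|\leq Ct^{-3/2}$. So for a large constant $B$,
\[
(\partial_s-\Delta_s)\big((s-t/2)|\nabla\Phi|^2+B\Phi^2\big)\leq CQ^2/t.
\]
Hence $|\nabla\Phi|\leq CQ/\sqrt t$ at time $t$, and $\Phi(\cdot,t)\geq Q/2$ on $B_t(x,c\sqrt t)$. Since $g(t)\leq Cg$, we have $B(x,\sqrt t)\subset B_t(x,C\sqrt t)$. Volume comparison for $g(t)$ and \eqref{eqn-volume} now give
\begin{equation}\label{eqn-I}
I\geq c\,Q\,V(x,\sqrt t).
\end{equation}

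For the upper bound, let $v$ solve $(\partial_s+\Delta_s)v=0$ on $[0,t]$ with $v(\cdot,t)=e^{-d_t(x,\cdot)/\sqrt t}$. The integral $\int v\Phi\,dV_s$ is independent of $s$, so $I=\int v(\cdot,0)\,dV$. Fix $y\in M$ and put
\[
\psi_s=\Big(1+e^{(n+1)(t-s)/t}\,d_s(y,\cdot)^2/t\Big)^{1/2}.
\]
As $\Ric_s\geq-(n+1)\omega_s/t$, the function $\psi_s$ is nonincreasing in $s$, and $\Delta_se^{\psi_s}\leq C_2t^{-1}e^{\psi_s}$. Thus $\exp(\psi_s+C_2(t-s)/t)$ is a supersolution of the backward equation. The triangle inequality gives $v(\cdot,t)\leq e^{-d_t(x,y)/\sqrt t}e^{\psi_t}$. Therefore
\[
v(y,0)\leq Ce^{-d_t(x,y)/\sqrt t}.
\]
By Lemma \ref{lem-upper} and Hamilton's distance estimate \cite[Section 17]{Ham}, $d_t\geq d-C\sqrt t$. So \eqref{eqn-tail} gives $I\leq CV(x,\sqrt t)$. Comparing with \eqref{eqn-I}, we obtain $Q\leq C$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-flow}]
Put $\tau=\min\{\tau_1,1/(2L)\}$. Let $t_1\leq\tau$ be the largest time such that $\ell\leq1/\tau$ on $M\times[0,t_1]$. It is positive, since $\ell$ is continuous and $\ell(\cdot,0)\leq1$. Now \eqref{eqn-apriori} holds, and Lemma \ref{lem-lower} gives $\ell\leq L\e\leq1/(2\tau)$ up to time $t_1$. Hence $t_1=\tau$, and Lemmas \ref{lem-upper} and \ref{lem-lower} give \eqref{eqn-smoothing}.
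\end{proof}

\section{Proof of Corollary \ref{cor-finite}}
In this section we use the following case of the collapsing theory of Cheeger-Fukaya-Gromov \cite{CFG}; see also \cite{Rong,PRT}. Given $m,D,\delta$, there is $v>0$ with the following property. On a closed simply connected Riemannian $m$-manifold with $|\sec|\leq1$, diameter at most $D$ and volume less than $v$, some torus acts smoothly without fixed points and preserves a metric $g'$ with
\begin{equation}\label{eqn-CFG}
e^{-\delta}g\leq g'\leq e^\delta g,\qquad|\nabla'-\nabla|\leq\delta.
\end{equation}
The consequence that simply connected K\"ahler manifolds do not collapse with bounded curvature and diameter is not new (cf.\ \cite{Ruan,Fang,Huang}), but we include the argument.

\begin{proof}[Proof of Corollary \ref{cor-finite}]
Constants now depend on $n,D,\Lambda$. By Theorem \ref{thm-flow} and Shi's estimates, $g(\tau)\leq Cg$ and $|\nabla^k\Rm(g(\tau))|\leq C_k$ for all $k\geq0$. We may therefore replace $g$ by $g(\tau)$. Part (1) follows from Theorem \ref{thm-gromov} and the Chern-Weil formula. That formula also bounds the volume from below if some Chern number is nonzero.

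Suppose that $M$ is simply connected and has very small volume. Let $\bar\omega$ be the average of $\omega$ under the torus action above. It is invariant, closed and cohomologous to $\omega$. By \eqref{eqn-CFG},
\[
|\bar\omega|\leq e^{2\delta}|\omega|,\qquad|\nabla\bar\omega|\leq C\delta.
\]
The exact form $\bar\omega-\omega$ is $L^2$-orthogonal to $\omega$, so the average of $|\bar\omega-\omega|^2$ is at most $C\delta$. The gradient bound and the diameter bound then give $|\bar\omega-\omega|\leq C\sqrt\delta$ everywhere.

For small $\delta$, the form $\bar\omega$ is therefore symplectic. Take a generating vector field whose flow is dense in the torus. It is Hamiltonian, since $b_1(M)=0$. A maximum point of its Hamiltonian is fixed by the torus, which is a contradiction. This proves the volume bound in (2).

By Cheeger-Gromov compactness, any sequence of manifolds as in (2) has a subsequence whose metrics and complex structures converge smoothly, after diffeomorphisms, on a fixed compact manifold. By Kuranishi's theorem \cite{Kur}, all complex structures sufficiently close to the limit are deformation equivalent to it. So there are only finitely many deformation classes.
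\end{proof}

\section{Proof of Theorem \ref{thm-splitting}}
In this section we reduce the theorem to the simply connected case by means of the Albanese map. We use the following results.
\begin{enumerate}
\item[(a)] (Kapovitch-Wilking \cite{KW}.) A closed $m$-manifold with $\Ric\cdot\diam^2\geq-\e(m)$ has a cover of degree at most $C(m)$ with nilpotent fundamental group.
\item[(b)] (Kapovitch-Wilking \cite{KW}.) If a closed $m$-manifold has $\Ric\geq-1$, diameter at most $D$ and finite fundamental group, then its universal cover has diameter at most $C(m,D)$.
\item[(c)] (Campana \cite{Cam}.) If a compact K\"ahler manifold $M$ has nilpotent fundamental group and surjective Albanese map $M\to A$, then $\pi_1(M)\to\pi_1(A)$ has finite kernel.
\end{enumerate}

\begin{lem}\label{lem-simply}
Given $n,D,\Lambda$, there is $\e>0$ such that every simply connected compact K\"ahler manifold $M^n$ with $\diam M\leq D$, $\bar S\leq\Lambda$ and $\BK\geq-\e$ is biholomorphic to a Hermitian symmetric space of compact type.
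\end{lem}

\begin{proof}
Take counterexamples $(M_j,g_j)$ with $\e_j\to0$. By the proof of Corollary \ref{cor-finite}, a subsequence of $(M_j,g_j(\tau))$ converges smoothly to a simply connected compact K\"ahler manifold $N$. By \eqref{eqn-smoothing}, $N$ has $\BK\geq0$. By \cite{HSW,Mok}, it is biholomorphic to a Hermitian symmetric space of compact type. Since $H^1(N,TN)=0$ by \cite{Bott}, Kuranishi's theorem shows that $M_j$ is biholomorphic to $N$ for large $j$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-splitting}]
Take a sequence of counterexamples to the first assertion with $\e\to0$. We omit the index and write $o(1)$ for quantities that tend to zero uniformly. After replacing $g$ by $g(\tau)$ and passing to the cover in (a), we may assume that $\pi_1(M)$ is nilpotent and
\[
\diam M\leq C,\qquad\BK\geq-o(1),\qquad|\nabla^k\Rm|\leq C_k.
\]
By \eqref{eqn-LY1}, a function $w\geq0$ with $\Delta w\geq-Cw$ is then bounded by a constant times its average.

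\emph{Step 1: the Albanese map.} Let $\beta$ be a holomorphic $1$-form such that $|\beta|^2$ has average $1$. The Bochner formula
\[
\Delta|\beta|^2=|\nabla\beta|^2+\Ric(\beta,\bar\beta)
\]
shows that $|\beta|\leq C$ and that $|\nabla\beta|^2$ has average $o(1)$. Interior estimates, applied after pulling back by exponential maps, give $|\nabla^2\beta|\leq C$. By volume comparison, $|\nabla\beta|=o(1)$ everywhere, and so $|\beta|=1+o(1)$.

Give the Albanese torus $A=\C^q/\Gamma$ the flat metric defined by the averaged $L^2$ inner product of holomorphic $1$-forms. We allow $q=0$. We have shown that the Albanese map $\alpha:M\to A$ is a submersion, that it distorts lengths of horizontal vectors by $1+o(1)$, and that $|\nabla d\alpha|=o(1)$.

Let $F$ be any fibre. Its second fundamental form is $o(1)$, so it has bounded curvature and $\BK\geq-o(1)$. It is connected, because $\pi_1(M)\to\Gamma$ is onto. Since $\pi_2(A)=0$, (c) shows that $\pi_1(F)$ is finite. We need to bound the intrinsic diameter of $F$, and for this we may assume that $q>0$.

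\emph{Step 2: a cover of bounded diameter.} We follow Gromov's device of passing to a sublattice. Since $\diam A\leq C$, we can approximate a large fixed multiple of a real orthonormal basis by lattice vectors. This gives a sublattice $\Gamma'$ of finite index, generated by vectors of length at most $C$, such that $A'=\C^q/\Gamma'$ has injectivity radius at least $10$. Let $M'=M\times_AA'$. It is a connected cover of $M$ with abelian deck group $\Gamma/\Gamma'$.

We claim that $\diam M'\leq C$. Otherwise, along a subsequence, the first nonzero eigenvalue of $M'$ is $o(1)$ by Cheng's estimate \cite{Cheng}. Choose a complex eigenfunction $\phi$ with $\max|\phi|=1$ that transforms by a character of the deck group. Then $|\phi|$ and $|d\phi|^2$ descend to $M$. The latter has average $o(1)$, and $\Delta|d\phi|^2\geq-C|d\phi|^2$. Hence $|d\phi|=o(1)$ and $|\phi|\geq\frac12$.

The closed form $\theta=\operatorname{Im}(d\phi/\phi)$ descends to $M$ and has norm $o(1)$. Its harmonic part is $\alpha^*\xi$ for a constant real $1$-form $\xi$ of norm $o(1)$. The periods of $\xi$ on $\Gamma'$ lie in $2\pi\mathbb Z$, and $\Gamma'$ has generators of bounded length. So $\xi=0$. Thus $\theta$ is exact on $M$, and $\phi$ itself descends to $M$. But a function on $M$ with mean zero and gradient $o(1)$ cannot have $\max|\phi|=1$. This proves the claim.

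\emph{Step 3: the fibres.} Regard $F$ as a fibre of $M'\to A'$. Horizontal lifts of radial segments retract the preimage of the ball of radius $3$ onto $F$. By Step 1, this retraction is $C$-Lipschitz. So two points of $F$ in one unit ball of $M'$ are at distance at most $C$ in $F$. By Step 2, a bounded number of unit balls cover $M'$. As $F$ is connected, $\diam F\leq C$.

By (b), the universal cover $\tilde F$ has bounded diameter. By Lemma \ref{lem-simply}, it is a Hermitian symmetric space of compact type once $\e$ is small. Since
\[
1=\chi(\mathcal O_{\tilde F})=|\pi_1(F)|\,\chi(\mathcal O_F),
\]
we have $F=\tilde F$. The fibres are rigid, so $\alpha$ is a holomorphic fibre bundle \cite{FG}. Its pullback to $\C^q$ is trivial by Grauert's Oka principle \cite{Gra}. Hence the universal cover of $M$ is $\C^q\times F$. This contradiction proves the first assertion.

If $M$ is not uniruled, then $\bar S\leq0$. Also $F$ must be a point, because otherwise it is covered by rational curves.

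\emph{Step 4: $n\leq2$.} By the above we may assume that $\bar S>1$. If $n=1$, then $M=\PP^1$. Let $n=2$. Since $K_M\cdot[\omega]<0$, we have $h^{2,0}=0$. So $M$ is projective and $[\omega]$ is a real ample class.

The normal bundle of a smooth curve $E\subset M$ is a quotient of $TM|_E$, so its curvature is at least $-\e\omega$. Hence
\begin{equation}\label{eqn-area}
E^2<0\quad\Longrightarrow\quad[\omega]\cdot E\geq2\pi/\e.
\end{equation}
The class $[\omega]+4\pi K_M$ is not nef, because its product with $[\omega]$ is $(1-\bar S)[\omega]^2<0$. By Mori's cone theorem, it is negative on a $K_M$-negative extremal ray. For $\e\leq\frac12$, \eqref{eqn-area} shows that this ray is not spanned by a $(-1)$-curve. So $M$ is $\PP^2$ or a $\PP^1$-bundle over a curve, and by (a) this curve has genus at most one. It only remains to exclude the Hirzebruch surfaces $\mathbb F_k$ with $k\geq1$.

Let $z:\mathbb F_k\to\PP^1$ be the ruling, $F$ a fibre and $E$ the negative section. Write $[\omega]=aF+b(E+kF)$. Then $b>0$ and $a=[\omega]\cdot E\geq2\pi/\e$. Since $E+kF$ is base point free, there is a smooth function $u_1$ such that, for every $\delta>0$,
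\[
u_\delta=u_1+\frac a{2\pi}\log\frac{|z|^2+\delta}{|z|^2+1}\quad\text{satisfies}\quad\iddbar u_\delta\geq-\omega.
\]
Apply Lemma \ref{lem-circle} to the metric $g/4$, with $s=\frac12$ and $z(x)=0$. This metric has diameter at most $\frac12$, so
\[
m_{u_\delta}(x,2r)-m_{u_\delta}(x,r)\leq4e^2/\log2.
\]
As $\delta\to0$ and then $r\to0$, the left side tends to $(a/2\pi)\log4$. This is impossible for small $\e$.
\end{proof}

\begin{rem}
Products with a small round $\PP^1$ show that Theorem \ref{thm-flow} fails without \eqref{eqn-average}. They are not counterexamples to Theorem \ref{thm-splitting}. To remove the bound on $\bar S$ there for $n\geq3$ by this method, one would have to keep the lower curvature bound through the singular times at which small rational curves disappear.
\end{rem}

\end{document}
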